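# Uniformization of orbifolds on projective space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We decide which orbifolds with underlying space $\mathbb P^n$, $n\ge10$, are quotients of a manifold by a finite group. This solves Fenchel's problem for smooth covers of these spaces. The criterion is numerical. It rests on a classification of all orbifolds on $\mathbb P^n$, uniformizable or not, in terms of complex reflection groups and divisors on families of curves.

## Introduction

An orbifold on a complex manifold $X$ is a smooth Deligne–Mumford stack with trivial generic stabilizer and coarse moduli space $X$. It is determined by its branch divisor, a hypersurface with an integer weight on each component. It is *uniformizable* if it is the quotient of a manifold by a finite group, that is, if $X$ has a smooth Galois cover with exactly this branching.

Fenchel's conjecture, proved by Bundgaard–Nielsen [BN] and Fox [Fo], settles the case of compact curves. The only exceptions, called *bad*, are $\mathbb P^1$ with one orbifold point and $\mathbb P^1$ with two points of different weights. The same question in higher dimension is known as the uniformization problem, or as Fenchel's problem for smooth covers [Ka], [Na].

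The results we know on $\mathbb P^n$ prescribe the divisor, the group or the cover in advance. Kato [Ka] treats line arrangements. Uludağ classifies the abelian uniformizations [U2] and constructs examples from symmetric powers of curves [U1]. Auffarth and Lucchini Arteche [AL] treat abelian varieties, following Yoshihara [Yo], and Luo and Zhang [LZ] treat covers by $\mathbb P^n$. Here we make no assumption on the orbifold. We show that it is built from factors of two kinds, defined precisely in Section 2.

- A *conical* orbifold is the pull-back of $[V/W]\to V/W$ by forms of degrees $\ell d_1,\dots,\ell d_r$. Here $W\subset GL(V)$ is an irreducible reflection group with degrees $d_1,\dots,d_r$, and $\ell\in\mathbb Q_{>0}$.
- A *spectral* orbifold is given by a family of orbifold curves, with underlying space $C_0\times\mathbb P^n$ or a $\mathbb P^1$-bundle, and by a divisor $Z$ in it which is finite of degree $d$ over $\mathbb P^n$. It is branched where two points of $Z$ collide, and possibly where $Z$ meets an orbifold point.

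**Theorem I.** *For $n\ge10$, every orbifold on $\mathbb P^n$ is a transversal fibre product of conical and spectral orbifolds.*

Our main result is the criterion. For each factor which is not spectral with a bad fibre, and each integer $k\ge1$, define $c(k)$ as follows.

| Factor | $c(k)$ |
|---|---|
| conical of rank $r$ | $0$ if $k\ell\in\mathbb Z$, and $r$ otherwise |
| fibre $\mathbb P^1$ without orbifold points | $0$ |
| fibre $\mathbb P^1$ with weight $m$ at $t=0,\infty$, and $Z=\{\sum_{j=0}^d a_jt^j=0\}$ | $0$, $d$ or $\infty$, according as $m$ divides all, some but not all, or none of the $k\deg a_j$ |
| fibre $[\mathbb P^1/\Gamma]$ with three orbifold points, and $Z$ of bidegree $(d,e)$ | $0$ if the order of $\Gamma$ divides $ke$, and $\infty$ otherwise |
| any other fibre | $\infty$ |

**Theorem II.** *Let $\mathcal X$ be an orbifold on $\mathbb P^n$, $n\ge10$, with factors $\mathcal X_i$ as in Theorem I. Then $\mathcal X$ is uniformizable if and only if*

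1. *no spectral factor has a bad fibre, and*
2. *for every $k\ge1$, the sum $\sum_ic_i(k)$ is either $0$ or greater than $n$.*

Theorem I is false for $n=8$ (Example 8.6), and we do not know whether it holds for $n=9$. We do not treat covers with singular total space, which Namba's formulation also allows.

Section 1 collects background and Section 2 contains the definitions. In Section 3 we split off conical factors. In Sections 4 and 5 we construct the covers $Z$ from the stabilizers alone. Section 6 embeds them in families of curves, and Section 7 completes the proof of Theorem I. In Section 8 we prove Theorem II and give examples. Appendix A contains an algebraization lemma.

## 1. Notations and background

### 1.1. Conventions

We work over $\mathbb C$ and use GAGA without comment. Throughout, $X=\mathbb P^n$ with $n\ge10$, and $H$ is the hyperplane class or any of its pull-backs.

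Near $x\in X$, an orbifold $\mathcal X$ is $[\mathbb C^n/W_x]$, where $W_x$ is a reflection group. By purity, this chart is the largest cover of the germ whose ramification indices divide the weights. Hence $\mathcal X$ is determined by its weighted branch divisor $D$; the local isomorphisms glue by [FMN, Prop. A.1] (see also [GS]).

A fibre product of orbifolds over $X$ is *transversal* if it is smooth. Suppose that $D=D'+D''$, and that every $W_x$ is the product of the reflection groups generated by the reflections over $D'$ and over $D''$. Then $\mathcal X$ is the transversal product of orbifolds branched along $D'$ and $D''$.

### 1.2. Reflection groups

We refer to [LT]. An irreducible reflection group is a symmetric group $\mathfrak S_l$, a group $G(m,p,l)$ with $m\ge2$ and $p\mid m$, or an exceptional group of rank at most $8$. The coefficients $a_j$ and $q$ of the following polynomials are basic invariants of $\mathfrak S_l$ and of $G(m,p,l)$:

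$$F=\prod(t-x_i)=t^l+a_{l-2}t^{l-2}+\dots+a_0,\tag{1.1}$$

$$F=\prod(t-x_i^m)=t^l+a_{l-1}t^{l-1}+\dots+a_1t+q^p.\tag{1.2}$$

We call these groups *large* if their rank is at least $5$. A large group determines its family and, in the second family, the coordinate axes.

A *parabolic* subgroup is the stabilizer of a vector. Those of $G(m,p,l)$ are conjugate in $G(m,1,l)$ to the groups $G(m,p,l_0)\times\prod\mathfrak S_{l_i}$. The pointwise stabilizers $G(m,p,j)$ of the coordinate subspaces are called *standard*.

### 1.3. Strata

A *stratum of rank $r$* is the normalization of the closure of a connected component of $\{x:\operatorname{rk}W_x=r\}$. It is finite over $X$ and has dimension $n-r$. The points above $x$ of all the strata are the conjugacy classes of parabolic subgroups $P\subset W_x$. The germ at $(x,P)$ is $\operatorname{Fix}(P)/N_{W_x}(P)$.

**Remark 1.3 (Transport).** If $(x,P)$ and $(x',P')$ lie on the same stratum, there is an isomorphism of reflection groups $P\cong P'$ preserving the strata of all parabolic subgroups. Indeed, $P=W_y$ for general $y$ near $x$ on the stratum, and $\mathcal X$ is locally a product along the connected set of general points.

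A stratum is *irreducible* if its group $P$ is. It is *terminal* if moreover $P$ is an irreducible factor of $W_x$ at each of its points.

### 1.4. Connectedness and Lefschetz theorems

The first lemma is the argument of Gaffney and Lazarsfeld [GL].

**Lemma 1.4.** *Let $g:M\to X$ be finite with $M$ irreducible. Let $\Theta\subset M$ be closed and irreducible, with $g$ unramified along $\Theta$ and $\dim\Theta+\dim M>n$. Then $g^{-1}(g(y))=\{y\}$ for $y\in\Theta$. In particular, $\Theta$ meets every closed subset of $M$ of dimension at least $n-\dim\Theta$.*

*Proof.* By the Fulton–Hansen theorem [FL], $\Theta\times_XM$ is connected. The diagonal copy of $\Theta$ is open and closed in it. ∎

For embeddings, the next lemma is due to Hironaka and Matsumura.

**Lemma 1.5.** *Let $\Sigma$ be a connected projective manifold of positive dimension, unramified over $X$. Let $U\supset\Sigma$ be the germ of manifold on which this map extends to a local isomorphism, and let $\widehat U$ be its completion along $\Sigma$. Every formal rational function on $\widehat U$ comes from $\mathbb C(X)$.*

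*Proof.* The normal bundle is ample, so such a function $\varphi$ is algebraic over $\mathbb C(X)$ [Ha, §6]. Let $X'$ be the normalization of $X$ in $\mathbb C(X)(\varphi)$. As $\widehat U$ is normal, $\widehat U\to X$ lifts to $X'$. Thus $X'\to X$ has formal sections, and is étale, along the image of $\Sigma$. By Lemma 1.4 its degree is one. ∎

**Theorem 1.6** ([FL, Thm. 9.1], [GM, II.1.2]). *Let $M$ be a connected local complete intersection of pure dimension $\mu$, let $g:M\to\mathbb P^N$ be quasi-finite, and let $\Lambda$ be a linear subspace of codimension $c$. For a small neighbourhood $\Lambda_\varepsilon$, the pair $(M,g^{-1}\Lambda_\varepsilon)$ is $(\mu-c)$-connected.*

We also use two results found in [La]. A submanifold of $X$ of codimension at most $3$ has Picard group $\mathbb ZH$ (Barth–Larsen). An effective Cartier divisor with ample normal bundle on a projective scheme is semiample (Zariski–Fujita).

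## 2. Definition of conical and spectral orbifolds

**Definition 2.1.** Let $W\subset GL(V)$ be irreducible with degrees $d_1\le\dots\le d_r$, and let $b_i$ be forms of degrees $\ell d_i>0$. Locally on $X$ they define a map to $V/W=\mathbb C^r$, up to the action of scalars on $V$. If the pull-backs of $[V/W]$ are smooth, they form a *conical* orbifold.

**Definition 2.2.** A *spectral datum* consists of:

- a family $C\to X$, which is $C_0\times X$ for a smooth projective curve $C_0$, or $\mathbb P(E)$ for a bundle $E$ of rank two;
- an irreducible divisor $Z\subset C$, finite of degree $d\ge5$ over $X$;
- disjoint sections $\sigma_i$ and integers $m_i\ge2$, $p_i\mid m_i$, such that $\sigma_i^*Z=p_iQ_i$ for nonzero divisors $Q_i$.

At a point of multiplicity $l$ of a fibre $Z_x$, choose a coordinate $t$ in which $Z$ has the equation (1.1), or (1.2) if the point lies on $\sigma_i=\{t=0\}$. Disregard the points of the second kind with $l=1$ and $p_i=m_i$. We require that all the remaining coefficients $a_j,q$ together have independent differentials at $x$.

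Let $\mathcal C$ be the root stack of $C$ with weights $m_i$ along the $\sigma_i$. The *spectral* orbifold is the normalization of $X\times_{\operatorname{Sym}^d_XC}[\mathcal C_X^d/\mathfrak S_d]$. Locally it is the pull-back, by these coefficients, of the product of the quotient stacks of the groups $\mathfrak S_l$ and $G(m_i,p_i,l)$. Its *fibre* is the orbifold curve $\mathcal C_x$.

**Remark 2.3.** Suppose that the genus is zero. If there are at least three sections, then $C$ is a product and they are constant. If there are one or two, then $E$ splits, and $Z=\{\sum a_jt^j=0\}$ with the sections at $t=0$, respectively $t=0,\infty$. The degree of the form $a_j$ is an affine function of $j$.

If there is one section and $\deg a_d=0$, the orbifold is conical with $W=G(m,p,d)$. We count it as conical only. In all the other cases every $\deg a_j$ is positive.

## 3. Conical factors

In this section we show that a terminal stratum comes from a conical factor. The order by order extension is in the spirit of Faltings [Fa].

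**Proposition 3.1.** *If $\mathcal X$ has a terminal stratum $\Sigma$ of rank $r\le n-2$, then $\mathcal X$ is a transversal product $\mathcal X'\times_X\mathcal X''$ with $\mathcal X'$ conical.*

*Proof.* The stratum is smooth and unramified over $X$. If $r=1$, it is a smooth hypersurface by Lemma 1.4, and we take the root stack along it. Assume $r\ge2$. Let $W\subset GL(V)$ be its group, $\nu=\gcd(d_i)$ the order of the centre, and $w_i=d_i/\nu$.

*Step 1: a line bundle.* On the germ $U$ of Lemma 1.5, the factor $W$ defines an orbifold with branch divisor $D_\Sigma$. Call *chart* a local submersion $a:U\to V/W$ which vanishes on $\Sigma$ and induces this orbifold.

Two charts lift to maps $v,v'$ from the same local uniformization to $V$. We have $v'=Av+O(v^2)$, where $A$ is a function on $\Sigma$ with values in the normalizer of $W$, defined modulo $W$. By Schur's lemma the scalars have finite index in the normalizer. After replacing $\Sigma$ by a connected finite étale cover, we can therefore choose charts $a_\alpha$ for which all $A_{\alpha\beta}$ are scalar. The cocycle $A_{\alpha\beta}^\nu$ defines a line bundle $L$ on $\Sigma$.

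The differential of the invariant of top degree makes $L^{w_r}$ a quotient of $T_X|_\Sigma$, so $L$ is ample. Let $\delta$ be the discriminant of $W$, of weighted degree $w$. The units $\delta(a_\beta)/\delta(a_\alpha)$ restrict to $A_{\alpha\beta}^{\nu w}$. Their $w$-th roots extend $L$ to $U$.

*Step 2: a formal chart.* View the $a_\alpha$ as local sections of $\bigoplus L^{w_i}$. Suppose that $v_\beta=v_\alpha+\phi_{\alpha\beta}$, with $\phi_{\alpha\beta}$ equivariant and of order $k+1\ge2$ in $v$. The leading terms form a cocycle on $\Sigma$ with values in
$$(V\otimes\operatorname{Sym}^{k+1}V^*)^W\otimes L^{-k/\nu},$$
a bundle which is zero unless $\nu\mid k$. Since $\dim\Sigma\ge2$, it is a coboundary by Kodaira vanishing. Correcting the $v_\alpha$ makes them agree to one more order. In the limit we get sections $a_i\in H^0(\widehat U,L^{w_i})$ forming a formal chart.

*Step 3: algebraization.* By Lemma 1.5, $a_i^{w_1}/a_1^{w_i}$ is a quotient of coprime forms. Every hypersurface meets the image $\overline\Sigma$ of $\Sigma$. Hence this quotient is $b_i^{w_1}/b_1^{w_i}$, for forms $b_i$ whose divisors pull back to those of the $a_i$. In particular $\deg b_i=\ell d_i$ for some $\ell$.

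Multiplying the $b_i$ by roots of unity, we get $b_i=u^{w_i}a_i$ near one point, with $u$ a unit. Every weighted homogeneous rational function of degree $0$ then takes the same value on $a$ and on $b$, near this point and hence on all of $\widehat U$. So $b$ is a chart along $\overline\Sigma$. Since each component of $D'=\{\delta(b)=0\}$ meets $\overline\Sigma$, it is a component of $D$ with the right weight. Write $D=D'+D''$.

*Step 4: splitting.* Let $s',s''\in W_x$ be reflections over $D'$ and $D''$. They lie in a parabolic subgroup of rank two, and the image of its stratum meets $\overline\Sigma$. By transport this subgroup is a product of two cyclic groups, so the roots of $s'$ and $s''$ are orthogonal. Thus $\mathcal X=\mathcal X'\times_X\mathcal X''$.

Let $Y$ be a local pull-back of $V\to V/W$ by $b$. It is a complete intersection. The image in $X$ of the singular loci of these pull-backs misses $\overline\Sigma$, so it has codimension at least $3$. A chart of $\mathcal X'$ covers a germ of $Y$ and is étale over it in codimension one. By purity for complete intersections [SGA2, X.3.4] it is étale. Hence $Y$ is smooth and $\mathcal X'$ is conical. ∎

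By induction on the number of components of $D$, it suffices to prove Theorem I under the following assumption, which we keep until the end of Section 7:

$(*)$ $\mathcal X$ *has no terminal stratum of rank at most $8$.*

## 4. Blocks

A small reflection group can occur in the two families in several ways; for instance $\mathfrak S_4=G(2,2,3)$. In this section we show that $\mathcal X$ makes a consistent choice.

**Lemma 4.1.** *Every irreducible stratum has a point $(x,P)$ at which $P$ lies in a large factor of $W_x$.*

*Proof.* If $\operatorname{rk}P\le8$, then by $(*)$ the group $P$ is somewhere properly contained in an irreducible factor. Repeat with this factor, using transport, until the rank exceeds $8$. ∎

**Definition 4.2.** A stratum of rank $j\in\{1,2\}$ is *marked* if it has a point $(x,P)$ at which $P$ is a standard $G(m,p,j)$ in a large factor. A parabolic subgroup is marked if its stratum is.

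**Lemma 4.3.** *Let $P$ be marked of rank $j$, and let $P'\supset P$ be parabolic of rank $j+1$. The pair $P\subset P'$ is isomorphic, preserving strata, to a pair in which $P$ is standard in a large factor. In particular, $P'$ is $G(m,p,j+1)$ or the product of $P$ with a cyclic group.*

*Proof.* Let $T$ be the stratum of $P$. At some point $P$ is standard in a standard $G(m,p,5)$. The stratum of the latter maps onto a subvariety $\Theta\subset T$ of dimension $n-5$. At each point of $\Theta$, the group $P$ is standard in a large factor $G(m,p,l)$.

There $T\to X$ is unramified, because the invariants of $G(m,1,l-j)$ on $\operatorname{Fix}(P)$ are restrictions of coefficients of (1.2). By Lemma 1.4, $\Theta$ meets every divisor of $T$. The points of $T$ at which the given pair occurs form a divisor. ∎

**Lemma 4.4.** *A marked subgroup $P$ which contains a reflection $s$ of a large factor is standard in that factor.*

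*Proof.* Suppose not. If $\operatorname{rk}P=1$, then $s$ is not diagonal, so it lies in a parabolic $\mathfrak S_3$. If $P$ is irreducible of rank two, it is an $\mathfrak S_3$ lying in an $\mathfrak S_4$. Both contradict Lemma 4.3.

There remains $P=G(2,2,2)=\langle s\rangle\times\langle s'\rangle$. By the first case and transport, $s$ and $s'$ are not marked, so they are not diagonal. As $P$ is not standard, $s'$ lies in another factor or moves two other coordinates. Then $P\subset\mathfrak S_3\times\langle s'\rangle$, which again contradicts Lemma 4.3. ∎

**Proposition 4.5.** *Each $W_x$ is a product of reflection groups $\mathfrak S_l$ and $G(m,p,l)$, called its blocks, in such a way that the marked subgroups are exactly the standard subgroups of rank one and two.*

*Proof.* Transport an irreducible factor of $W_x$ into a large factor, by Lemma 4.1. This identifies it with an $\mathfrak S_l$ or a standard $G(m,p,l)$. By Lemma 4.4, its marked subgroups are the standard ones.

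A marked subgroup lying in no irreducible factor is a $G(2,2,2)=\langle s\rangle\times\langle s'\rangle$. If the factor of $s$ had rank at least two, then $s$ would lie in an irreducible parabolic $P_1$ of rank two, and $P_1\times\langle s'\rangle$ would contradict Lemma 4.3. So $\langle s\rangle$ and $\langle s'\rangle$ are factors. The reflection $s$ has no second partner $s''$, by Lemmas 4.3 and 4.4 applied to $\langle s,s',s''\rangle$. We merge each such pair into one block. ∎

It follows that every marked stratum is smooth and unramified over $X$. By Lemma 1.4 it is a submanifold of $X$.

## 5. Spectral covers

In this section we glue the local covers defined by (1.1) and (1.2) into covers of $X$.

### 5.1. The local covers

Let $B\subset W_x$ be a block with $l\ge2$, and let $\rho:W_x\to B\to\mathfrak S_l$ be the natural map. The kernel of $\rho|_B$ is generated by the marked reflections and by the products of two unmarked reflections in a marked subgroup. The transpositions are the images of the unmarked reflections. So $\rho$ is determined by $\mathcal X$ up to conjugation.

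Put $Z_B=\mathbb C^n/\rho^{-1}(\mathfrak S_{l-1})$. This is the hypersurface $F=0$ of (1.1) or (1.2), which is normal. It is singular only if $p\ge2$, along $t=q=a_1=0$. Its group of automorphisms over $X$ is $\mathbb Z/2$ for $l=2$ and is trivial for $l\ge3$. By Proposition 4.5, its germ at a nearby point is étale or is the cover attached to a block at that point.

The ramification divisors $F=F'=0$ are reduced complete intersections. They glue to a scheme $R$, finite over $X$, whose points are the pairs $(x,B)$. The locus $l\ge3$ is the Cartier divisor $S=\{F''=0\}$. Put $R^\circ=R\setminus S$.

### 5.2. Positivity

On $R$ consider $\theta=\omega_{Z_B/X}|_R$ and $\lambda=\Omega_{Z_B/X}$. These line bundles glue up to sign, so they define classes in $\operatorname{Pic}(R)_{\mathbb Q}$. The normal bundle of $\{F=0\}$ is $\theta-\lambda$. On the locus $l\ge k$, the derivative $F^{(k)}$ is a section of $\theta+(k-1)\lambda$, which vanishes exactly where $l>k$. In particular $S\equiv\theta+\lambda$.

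For a smooth global cover, the ampleness of $\theta$ is a theorem of Ein [Ei]. We need it before any cover exists.

**Lemma 5.1.** *The class $\theta-\frac12H$ is nef, and $\theta+\lambda$ is ample on $S$.*

*Proof.* Let $\gamma\subset R$ be an irreducible curve, with $l=k$ at its general point. Then $(\theta+(k-1)\lambda)\gamma\ge0$.

Suppose that $Z_B$ is smooth at the general point of $\gamma$. The derivative of $F$ along $X$ is a nonzero map $T_X\to\theta\otimes\lambda^{-1}$ on $\gamma$. As $T_X(-1)$ is globally generated, $(\theta-\lambda)\gamma\ge H\gamma$. Hence $k\,\theta\gamma\ge(k-1)H\gamma$.

Otherwise, the Hessian of $F$ is well defined along $\gamma$. Its discriminant $v\mapsto F_{tv}^2-F_{tt}F_{vv}$ is a map $\operatorname{Sym}^2T_X\to\theta^{\otimes2}$, which is nonzero on $\partial/\partial a_1$. Hence $\theta\gamma\ge H\gamma$.

This proves the first claim, so $\theta$ is ample. If $\gamma\subset S$, then $k\ge3$, and therefore $(\theta+\lambda)\gamma\ge\frac12\theta\gamma$. ∎

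**Lemma 5.2.** $H^2_c(R^\circ,\mathbb Z/2)=0$.

*Proof.* The divisor $S$ is semiample, so $R^\circ$ is proper over an affine scheme. By Lemma 4.1, $S$ meets every irreducible component of $R$, necessarily in dimension $n-2$. The map $R^\circ\to X$ is unramified. By Lemma 1.4, $R^\circ$ therefore contains no complete surface, and the proper map has fibres of dimension at most one.

Since $R^\circ$ is a local complete intersection, $\mathbb Z/2[n-1]$ is perverse. Its direct image lies in perverse degrees $\ge-1$. Artin vanishing gives $H^i_c(R^\circ,\mathbb Z/2)=0$ for $i<n-2$ [BBD, 4.1 and 4.2.4]. ∎

### 5.3. The global covers

**Proposition 5.3.** *Let $R_0$ be a connected component of $R$. There is a finite cover $f:Z\to X$, with $Z$ irreducible, whose ramification divisor is $R_0$ and whose germ at $(x,B)\in R_0$ is $Z_B$. The divisor $R_0$ is ample, the degree $d$ is at least $5$, and the monodromy group is $\mathfrak S_d$.*

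*Proof.* The covers $Z_B$ form a gerbe on $R$, banded by the extension by zero of $\mathbb Z/2$ from $R^\circ$. By Lemma 5.2 they glue along $R_0$. By Lemmas 5.1 and A.1, there is a normal finite cover $Z$ which has these germs along a divisor $R_0\subset Z$.

Its ramification divisor is $R_0+R'$, with $R'$ disjoint from $R_0$. Suppose that $R'\ne0$. Restrict to the normal surface above a general plane, with Mumford's intersection product. As $R_0^2>0$, the Hodge index theorem gives a component $G$ of $R'$ with $G^2<0$ and $R'G<0$. Then
$$KG=(R_0+R'-3H)G<-3.$$
On the minimal resolution, however, $KG\ge\widetilde K\widetilde G\ge-2-\widetilde G^2\ge-1$. Hence $R'=0$, and $f$ is étale outside $R_0$ by purity.

The divisor $R_0$ is semiample, and it meets every curve by Lemma 1.4, so it is ample. It contains a point with $l\ge5$. Finally, the monodromy group is transitive and generated by transpositions. ∎

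From now on we fix a component and write $R$ for $R_0$. The variety $Z$ is a local complete intersection with quotient singularities. Thus $f$ is flat, and Kodaira vanishing and Hodge theory hold on $Z$.

## 6. Families of curves

In this section we prove the following result. For smooth triple covers, compare Fujita [Fu].

**Proposition 6.1.** *The cover $Z$ embeds over $X$ in a product $C_0\times X$ or in a $\mathbb P^1$-bundle.*

We study $Z_2=Z\times_XZ$. A subscript $1$ or $2$ on a class denotes its pull-back from the corresponding factor.

**Lemma 6.2.** *The map $\operatorname{Pic}(Z\times Z)\to\operatorname{Pic}(Z_2)$ is surjective, with kernel generated by $H_1-H_2$. The kernel of $H^3(Z\times Z,\mathbb R)\to H^3(Z_2,\mathbb R)$ is $(H_1-H_2)H^1(Z\times Z,\mathbb R)$.*

*Proof.* We use Deligne's join construction [FL]. Let $J\to Z\times Z$ be the $\mathbb C^*$-bundle of $H_1-H_2$. It is finite over an open subset of $\mathbb P^{2n+1}$, and $Z_2$ is the preimage of a linear space of codimension $n+1$ contained in this subset. By Theorem 1.6, $H^i(J,\mathbb Z)=H^i(Z_2,\mathbb Z)$ for $i<n$.

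The Gysin sequence gives the second claim. Since $H_1-H_2$ is injective on $H^1$, it also shows that restriction is bijective on $H^1(\mathbb Z)$, and is the quotient by $H_1-H_2$ on $H^2(\mathbb Z)$.

Beilinson's resolution of the diagonal pulls back to a resolution of the ideal of $Z_2$ by the sheaves $f^*\mathcal O(-j)\boxtimes f^*\Omega^j(j)$, $j\ge1$. The first factor has cohomology only in degree $n$. The second has none in degrees below $j$, as its Koszul resolution by $n+1-j$ sums of negative line bundles shows. So restriction is bijective on $H^1(\mathcal O)$ and $H^2(\mathcal O)$. The exponential sequence gives the first claim. ∎

*Proof of Proposition 6.1.* The variety $Z\setminus R$ is smooth and affine. The Lefschetz theorem and Kodaira vanishing give $\operatorname{Pic}Z=\operatorname{Pic}R$, so $\lambda$ extends to $Z$.

We have $Z_2=\Delta\cup Z'$, where $\Delta$ is the diagonal and $Z'$ is integral. The intersection $\Delta\cap Z'$ is $R$. It is the Cartier divisor $t_1=t_2$ on $Z'$, with normal bundle $\lambda^{-1}$. Glue $\mathcal O_{Z'}(R)$ to $\lambda^{-1}$ on $\Delta$. This gives a line bundle $\mathcal L$ on $Z_2$ with a section $s$, locally a unit times $t_1-t_2$, whose zero scheme is $\Delta$.

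By Lemma 6.2, $\mathcal L$ extends to $Z\times Z$. Write the class of the extension as
$$c=\xi_1+\eta+\xi'_2,\qquad \eta\in H^1(Z)\otimes H^1(Z).$$

*Case $\eta=0$.* By the seesaw principle the extension is a product $\xi\boxtimes\xi'$. The bundle $\mathcal L$ is invariant under the exchange of the factors, so $\xi'=\xi(j)$ by Lemma 6.2. Thus $s$ is a section of $f_*\xi\otimes f_*\xi(j)$ on $X$. The exchange multiplies $s$ by a constant, which is $-1$ by the local form of $s$.

On the Galois closure of $Z$, the pull-back $s_{ik}$ vanishes simply along the fixed divisor $R_{ik}$ of the transposition $(ik)$, and nowhere else. The Pfaffian $s_{12}s_{34}-s_{13}s_{24}+s_{14}s_{23}$ vanishes on $R_{12}$, $R_{34}$ and $R_{13}$. Its quotient by $s_{12}s_{34}$ is therefore a regular function with a zero, so it is $0$.

Hence $s$ has rank at most two. It vanishes on no fibre, since $\Delta_x\ne Z_x\times Z_x$. So its image is a subbundle $E\subset f_*\xi$ of rank two, and locally $s=e_1\otimes e_2-e_2\otimes e_1$. The sections $e_1,e_2$ have no common zero $y$, since $\{y\}\times Z_x\not\subset\Delta$. They define a map $Z\to\mathbb P(E)$ with $Z\times_{\mathbb P(E)}Z=\Delta$, which is therefore an embedding.

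*Case $\eta\ne0$.* Let $u\in H^1(Z,\mathbb R)$. The class $u_1-u_2$ vanishes near $\Delta$, and $c$ vanishes on $Z_2\setminus\Delta$. So
$$(u_1-u_2)\,c=0\quad\text{in }H^3(Z_2).\tag{6.3}$$
Write $\eta=\sum e^i\otimes u^i$, where the $u^i$ form a basis. By Lemma 6.2, the Künneth component of type $(2,1)$ gives
$$u^ke^i\equiv\delta_{ki}\,\xi\pmod{\mathbb RH}.\tag{6.4}$$
For $e\ne0$, the product of $e$ with its image under the Weil operator is a nonzero $(1,1)$-class of square zero. It is not a multiple of $H$. Hence, for any solution of (6.3), $\xi\in\mathbb RH$ implies $\eta=0$.

In our case $\xi\notin\mathbb RH$, so the $e^i$ form a basis. All products of classes of degree one then lie in the plane $\mathbb R\xi+\mathbb RH$, which is of type $(1,1)$. Thus any two holomorphic $1$-forms have zero wedge product. The Albanese map is therefore a fibration $\varphi:Z\to C_0$ over a smooth curve, with $H^1(C_0,\mathbb Z)=H^1(Z,\mathbb Z)$.

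Let $c_0$ be the pull-back of the class of the diagonal of $C_0$. It satisfies (6.3). By (6.4) there is a real number $\kappa$ such that $c-\kappa c_0$ has $\xi\in\mathbb RH$, and hence $\eta=0$. The middle component of $c_0$ is unimodular, so $\kappa\in\mathbb Z$. By symmetry the component $\xi'$ of $c-\kappa c_0$ also lies in $\mathbb RH$. So $c-\kappa c_0=bH$ on $Z_2$, and (6.3) with Lemma 6.2 forces $b=0$.

The map $\varphi$ does not factor through $X$, so the diagonal of $C_0$ pulls back to a divisor $D_0$ on $Z'$. We have $D_0\ge R$ and $R\equiv\kappa D_0$. Comparing degrees gives $\kappa=1$ and $D_0=R$. Thus $Z\times_{C_0\times X}Z=\Delta$, and $(\varphi,f)$ is an embedding. ∎

## 7. Marked sections

In this section we find the orbifold points of the family $C\supset Z$ and prove Theorem I.

Let $T\subset X$ be a marked stratum of rank two and of type $(m,p)$. It lifts to the ramification divisor of one of the covers $Z$. If $p<m$, let $Q\supset T$ be the marked hypersurface given by its diagonal reflections. Two strata $T$ with the same $Q$ would meet in a common block, so they coincide.

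**Proposition 7.1.** *There is a section $\sigma$ of $C$ through the lift of $T$ such that $\sigma^*Z=pQ$ for a divisor $Q$, which is the given one if $p<m$. The preimage of $R$ in $Q$ is $T$.*

*Proof.* Let $\Sigma\subset T$ be the locus $l\ge3$. It is a submanifold of $X$ of codimension three, with local ideal $I=(q,a_1,a_2)$. The function $t$ of (1.2) extends to a fibre coordinate on $C$, so $t=0$ is a local solution. We describe the local solutions and glue them on the completion along $\Sigma$.

*Case $p<m$.* Near a point of $\Sigma$, the preimage of $Q$ in $Z_B$ has exactly one component of degree one. The divisor $\{t=0\}\subset Z$ is $p$ times this component. It is therefore intrinsic, and it is a section over $pQ$. Its local extensions to $X$ are $t=hq^p$, and they all satisfy $\sigma^*Z=pQ$.

If local extensions differ by functions $h\in I^j$, their differences define a cocycle in
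$$\lambda^{-1}(-pQ)\otimes I^j/I^{j+1}=\theta^{-1}\otimes I^j/I^{j+1}.$$
The flag $\Sigma\subset T\subset Q\subset X$ filters $I/I^2$ by negative line bundles. By Kodaira vanishing the cocycle is a coboundary. Induction on $j$ gives a formal section.

*Case $p=m$.* Call a local section *admissible* if it passes through the lift of $T$ and $\sigma^*Z$ is divisible by $m$. Write $F=q^m+tA(t)$, so that $(q,A(0))$ is the ideal of $T$ and $A'(0)\in I$.

Let $t=\tau$ be admissible, with $F(\tau)=q'^m$. Then $\tau A(\tau)=\prod_\zeta(q'-\zeta q)$, where $\zeta^m=1$. The element $A(\tau)\equiv a_1\bmod I^2$ is prime. After multiplying $q'$ by a root of unity, we get a function $h$ with
$$q'=q+hA(\tau),\qquad \tau=h\,(q'^{m-1}+q'^{m-2}q+\dots+q^{m-1}).\tag{7.2}$$
Conversely, for every $h$ these equations have a unique solution $\tau\in I$, and it is admissible. The functions $q'$ and $F'(\tau)$ again generate the ideal of $T$. So this description applies with any admissible section as the origin.

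On $\Sigma$, the conormal bundle of $T$ has the subbundle $\theta^{-1}$ spanned by $dF'=da_1$. Let $M^{-1}$ be the quotient, spanned by $dq$. The self-intersection formula gives $\theta\cdot M=(\deg T)H^2$, so $M$ is ample. Hence $I/I^2$ is again filtered by negative line bundles. The equation $F(0)=q^m$ gives $mM=\theta-\lambda$. So
$$m(\theta-M)=(m-2)\theta+(\theta+\lambda)$$
is ample by Lemma 5.1.

An admissible section determines the splitting $\langle dq\rangle$ of this conormal bundle, and (7.2) changes it by $h|_\Sigma$. As $H^1(\Sigma,M\otimes\theta^{-1})=0$, we can make the local splittings agree. The local sections then differ by functions $h\in I$.

If $h\in I^j$ with $j\ge1$, then $\tau\equiv mhq^{m-1}\bmod I^{j+m}$. The differences thus define a cocycle in
$$\lambda^{-1}\otimes M^{1-m}\otimes I^j/I^{j+1}=M\otimes\theta^{-1}\otimes I^j/I^{j+1}.$$
It is a coboundary by Kodaira vanishing, and we again obtain a formal section.

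*Algebraization.* By Lemma 1.5, the formal section is a rational section, regular along $\Sigma$. In positive genus it is constant. For $\mathbb P(E)$, its indeterminacy locus is empty or of codimension two; as it misses $\Sigma$, it is empty.

Every component of $\sigma^*Z$ meets $\Sigma$, so $\sigma^*Z=pQ$. The preimage of $R$ in $Q$ is locally cut out in $X$ by two equations. Each of its components therefore meets $\Sigma$, where it agrees with $T$. It has no embedded components, so it equals $T$. ∎

*Proof of Theorem I.* We may assume $(*)$. Each connected component of the scheme $R$ of Section 5 gives a divisor $Z\subset C$, and each $T$ gives a section of one of these families.

Two sections of the same family differ over the intersection of their strata, because a block determines a single $T$. This intersection has positive dimension. The locus where the sections agree is a divisor or is empty, so it is empty.

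It remains to check the condition on differentials in Definition 2.2. For each block, we claim that the coefficients computed in $C$ generate the same ideal as those of (1.1) or (1.2).

- For $\mathfrak S_l$, this is the ideal of the image of $F=\dots=F^{(l-1)}=0$.
- For $G(m,p,l)$ with $l\ge2$, the pair $(q,a_1)$ defines $T$ by Proposition 7.1. On $T$, the other coefficients define $F''=\dots=F^{(l-1)}=0$.
- For $l=1$ and $p<m$, it is the ideal of $Q$.

These schemes do not depend on the fibre coordinate, which proves the claim. The basic invariants of all the blocks at $x$ are part of a coordinate system, so the coefficients computed in the families $C$ are too. We have obtained spectral orbifolds whose product is transversal and has branch divisor $D$. This product is $\mathcal X$. ∎

## 8. Uniformization

In this section we prove Theorem II, by first uniformizing the factors on the affine cone.

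### 8.1. Fundamental groups of the cones

Let $X^*=\mathbb C^{n+1}\setminus0$, and let $\mathcal X^*$ be the pull-back of $\mathcal X$. The flow $x\mapsto e^{2\pi i\tau}x$, $\tau\in\mathbb C$, lifts to every finite étale cover of $\mathcal X^*$. We write $z$ for its time-one map.

On a general affine plane, the branch divisors of two factors meet transversally and not at infinity. The Zariski–Lefschetz theorem and the product theorem of Oka and Sakamoto [OS] give
$$\pi_1(\mathcal X^*)=\prod\pi_1(\mathcal X_i^*).\tag{8.1}$$

Consider a factor which is conical, or spectral of genus zero with one, two or three sections. Its coefficients form an affine space $\mathbb A$ with positive weights $e_1,\dots,e_N$. In the spectral case, the value of the equation of $Z$ at the $i$-th marked point is replaced by its $p_i$-th root. Definitions 2.1 and 2.2 give a universal orbifold $\mathcal A$ on $\mathbb A$, respectively on $\mathbb A\setminus0$. The orbifold $\mathcal X_i^*$ is its pull-back by a homogeneous map $a$ which is transversal to the strata.

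**Lemma 8.2.** *For such a factor, $\pi_1(\mathcal X_i^*)=\pi_1(\mathcal A)$.*

*Proof.* Let $M$ be the complement of the universal branch divisor in the total space of $\bigoplus\mathcal O_X(e_j)$, with fibre coordinates $y_j$. For $k$ divisible by all $e_j$, the forms $x_i^k$ and $(y_j-a_j(x))^{k/e_j}$ define a quasi-finite map from this total space to a projective space. The graph of $a$ is the preimage of a linear space of codimension $N$.

By transversality, the trace on $M$ of a small neighbourhood of the graph retracts onto the trace of the graph. Theorem 1.6 shows that the inclusion of the latter in $M$ is $n$-connected. Pull back to $X^*$, which is simply connected. Then $a$ induces an isomorphism between the fundamental groups of the complements of the branch divisors. It matches the meridians, and the lemma follows. ∎

**Lemma 8.3.** *Let $\mathcal X_i$ be spectral of genus zero without sections. The profinite completion of $\pi_1(\mathcal X_i^*)$ is $\mathfrak S_d$.*

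*Proof.* Here $Z$ is smooth, and $\mathcal X_i=[\widetilde Z/\mathfrak S_d]$ for the Galois closure $\widetilde Z$. The divisor $R$ is smooth and ample [Ei], hence irreducible. We first show that $-\lambda\cdot R\cdot H^{n-2}>0$.

On $C$, put $\xi=-\lambda/2$. Then $\xi^2=\kappa H^2$, $Z\equiv d\xi+eH$ and $\theta=(d-2)\xi+eH$, for some numbers $\kappa,e$. We have $e>0$, because $\deg R=(2d-2)e$. We must show that $e^2+d(d-2)\kappa>0$, and we may assume $\kappa<0$.

Substitute $H=1$ and $\xi=i\sqrt{-\kappa}$. Intersection numbers become imaginary parts, up to a positive factor. Let $\alpha>\beta>0$ be the arguments of $Z$ and $\theta$. The inequalities $Z\theta^kH^{n-k}>0$, for $k\le n$, give $\alpha+n\beta<\pi$. Hence
$$-d(d-2)\kappa/e^2=\tan\alpha\tan\beta\le\tfrac53\tan^2\tfrac{\pi}{11}<1.$$

Now take a connected finite Galois cover of $\mathcal X_i^*$ which dominates the pull-back of $\widetilde Z$. Its group is generated by reflections. Its quotient by the flow is a finite étale cover of $\widetilde Z$. There the components of the preimage of $R_{12}$ are disjoint and have normal bundle $\lambda^{-1}$. By the inequality just proved and the Hodge index theorem, there is only one.

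So exactly one reflection $s_\tau$ lies over each transposition $\tau$. These reflections satisfy $s_\tau^2=1$ and $s_\tau s_{\tau'}s_\tau=s_{\tau\tau'\tau}$, which is a presentation of $\mathfrak S_d$. ∎

### 8.2. Proof of Theorem II

*Bad fibres.* Suppose that a factor has weights $m_1>m_2$ at $t=0,\infty$, where $m_2=1$ is allowed. Put $g=\gcd(m_1,m_2)$. Let the torus $\{\tau\in(\mathbb C^*)^d:\prod\tau_j=1\}$ act on $(\mathbb C^2\setminus0)^d$, with $\tau_j$ acting on $(u_j,v_j)$ with weights $(m_2/g,m_1/g)$. The quotient stack is simply connected.

The polynomial $\prod(v_j^{m_2}t-u_j^{m_1})$ defines a representable map from this stack to $\mathcal A$. The stabilizer along $u_1=u_2=0$ is nontrivial. So a nontrivial element of the stabilizer $G(m_1,p_1,2)$ dies in $\pi_1(\mathcal A)$. By Lemma 8.2 and (8.1), it dies in $\pi_1(\mathcal X)$, and $\mathcal X$ is not uniformizable.

*Covers of the factors.* Assume now condition (1). We construct manifolds $Y_i$, finite and étale over $\mathcal X_i^*$, and describe $z$ on them.

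(a) For a conical factor, let $Y_i$ be the pull-back of $V$. Here $z$ is the scalar $e^{2\pi i\ell}$.

(b) In genus zero without sections, let $Y_i$ be the pull-back of $\widetilde Z$. Here $z=1$.

(c) Suppose that the fibre is $[\mathbb P^1/\Gamma]$ with $\Gamma\ne1$. Write the quotient map as $t=\Phi/\Psi$, with forms of degree $|\Gamma|$. Let $K$ be the simply connected manifold of nonzero tensors $w_1\otimes\dots\otimes w_d$ in $(\mathbb C^2)^{\otimes d}$.

The value of $\prod(\Psi(w_j)t-\Phi(w_j))$ at a marked point of weight $m$ is an $m$-th power on $K$. This polynomial therefore defines a finite étale map $K\to\mathcal A$, and we let $Y_i$ be its pull-back.

With three marked points, $z$ is the scalar $e^{2\pi ie/|\Gamma|}$. With two, take $t=u^m/v^m$. Then $z$ multiplies a coordinate of $(\mathbb C^2)^{\otimes d}$ containing $j$ letters $v$ by $e^{2\pi i\deg a_j/m}$. If $z^k$ is not scalar, it rotates each factor $\mathbb P^1$ nontrivially. Its fixed points in $K$ are then the coordinate axes for which $m\mid k\deg a_j$, and they have codimension $d$.

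(d) In the remaining case $C$ is a product, and by [BN], [Fo] the fibre has a finite étale cover by a curve $\widetilde C$ of positive genus. Pulling back $\widetilde C^d$ gives a projective manifold which is finite and étale over $\mathcal X_i$.

Let $e>0$ be the degree of the hypersurface $Z\cap(\{y\}\times X)$, for general $y\in C_0$. On this manifold, $eH$ is the pull-back of $\mathcal O(y)^{\boxtimes d}$. Fix $N$. After enlarging $\widetilde C$, this bundle is an $eN$-th power. After a further étale cover, which kills a torsion line bundle, we have $\mathcal O(-1)=L^N$. Let $Y_i$ be the $\mathbb C^*$-bundle of $L$ over a component. Then $z$ has order $N$ and $\langle z\rangle$ acts freely. We use the same $N$ for all these factors, divisible by the orders of $z$ in (a)–(c).

*Conclusion.* The fibre product $Y$ of the $Y_i$ is a manifold, finite and étale over $\mathcal X^*$, and connected by (8.1). The flow gives an effective action of $\mathbb C^*$ on $Y$, whose stabilizers lie in $\langle z\rangle$. The stack $[Y/\mathbb C^*]$ is finite and étale over $\mathcal X$.

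If there is a factor of type (d), the action is free, so $\mathcal X$ is uniformizable. Condition (2) holds as well.

Otherwise, $Y$ has no nontrivial connected finite étale cover, by (8.1) and Lemmas 8.2 and 8.3. The same is then true of $[Y/\mathbb C^*]$. So $\mathcal X$ is uniformizable if and only if $\langle z\rangle$ acts freely.

By (a)–(c), $z^k=1$ exactly when $\sum c_i(k)=0$. If $c_i(k)=\infty$, then $z^k$ has no fixed point on $Y_i$. If $c_i(k)$ is finite, its fixed points on $Y_i$ lie over a union of common zero sets of $c_i(k)$ forms, along which the stabilizers of $\mathcal X_i$ have rank at least $c_i(k)$. These sets have a common point if $\sum c_i(k)\le n$. By transversality, they have none if $\sum c_i(k)>n$. Thus $\langle z\rangle$ acts freely if and only if (2) holds. ∎

### 8.3. Examples

**Example 8.4.** Let $D$ be a simple normal crossing divisor whose components have degrees $e_i$ and weights $m_i$. The factors are conical of rank one, with $\ell=e_i/m_i$. The criterion says that, for each $k$, the number of indices with $m_i\nmid ke_i$ is $0$ or greater than $n$. This is the abelian case studied in [U2].

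**Example 8.5.** Let $d\ge n$, and let $q,a_1,\dots,a_d$ be general forms with $\deg a_j=2\deg q>0$. The discriminant of $q^2+a_1t+\dots+a_dt^d$, with weight $2$, defines an orbifold whose stabilizers are Weyl groups of types $A$ and $D$. Its fibre is bad. So it is not uniformizable, and neither is any transversal product containing it.

**Example 8.6.** Let $\Lambda$ be the $E_8$ lattice, with Weyl group $W$, and let $J$ be an elliptic curve. By Looijenga [Lo], the ring of $W$-invariant theta functions on $J\otimes\Lambda$ is a weighted polynomial ring in nine variables. This gives an orbifold on $\mathbb C^9\setminus0$ with irreducible branch divisor. Its stabilizers include $W(E_8)$ and, over a $2$-torsion point, $W(D_8)$.

Pull it back to $\mathbb P^8$ by nine general forms whose degrees are the weights. Every component of the branch divisor passes through a point of type $E_8$. If Theorem I held, every factor would be conical of type $E_8$. This is impossible, because $W(D_8)$ is not a parabolic subgroup of $W(E_8)$.

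## Appendix A. Algebraization along a divisor

The argument below is of the kind used by Griffiths and Gieseker [Gi]. We include it because our spaces are singular.

**Lemma A.1.** *Let $\mathfrak Z$ be the completion, along a connected component $R$, of a gluing of the covers $Z_B$. Then $\mathfrak Z$ is the completion of a normal irreducible finite cover $Z\to X$ along a divisor.*

*Proof.* The thickenings of $R$ are finite over $X$, hence projective. Put $L=\mathcal O_{\mathfrak Z}(R)$, so that $L|_R=\theta$ is ample. As $R$ is Cohen–Macaulay, $H^1(R,\theta^k)=0$ for $|k|\gg0$.

Hence $H^1(\mathfrak Z,L^j)$ is finite dimensional. The maps $H^1(L^{j-1})\to H^1(L^j)$ are surjective for large $j$, so they are eventually bijective. Thus $H^0(\mathfrak Z,L^j)\to H^0(R,\theta^j)$ is surjective for $j\gg0$. For such $j$, the sections of $L^j$ define a map $\mathfrak Z\to\mathbb P^N\times X$ which embeds $R$ and is surjective on complete local rings.

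Since $2\theta-H$ is nef,
$$h^0(\mathfrak Z,L^j(i))\le\sum_{k=-2i}^{j}h^0(R,\theta^k(i))=O((i+j)^n).$$
The Zariski closure of the image therefore has dimension $n$. It is integral because $\mathfrak Z$ is normal and connected, and the map lifts to its normalization $\overline Z$.

At the points of $R$, the maps of complete local rings are surjections between domains of dimension $n$, hence isomorphisms. So $\overline Z\to X$ is quasi-finite along $R$, and its Stein factorization $Z$ is the required cover. ∎

By Artin approximation, the germs of $Z$ along $R$ are also analytically isomorphic over $X$ to the $Z_B$.
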